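# The one-sided Wilcoxon test is admissible; in large samples the two-sided test is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** A test is admissible if no test of the same level is always at least as powerful and sometimes more powerful. Two old questions ask whether Wilcoxon's rank sum test has this property. Is the one-sided test admissible among all tests, including those that use the numerical responses? Is the two-sided test admissible even among rank tests? The first answer is yes, against stochastically ordered alternatives, for all sample sizes and all attainable levels. The second answer is no: at any fixed level, in large samples of comparable size, another rank test has the same size, at least as much power against every pair of continuous distributions, and more power against every Normal shift. Both answers hold for the Normal scores test, the Savage test and other linear rank tests with monotone scores. The proofs compare the actual experiment with uniformity trials, in which the distribution of the ranks is known.

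## 1 Introduction: Two Questions about Rank Tests

### 1.1 What is an admissible test?

An experiment yields $m$ control responses from a continuous distribution $F$ and $n$ treated responses from a continuous distribution $G$, all independent. The hypothesis of no effect says that $F=G$. One test dominates another, of size $\alpha$, if it also has level $\alpha$, is never less powerful, and is sometimes more powerful. A test that is not dominated is admissible.

Lehmann (1953) showed that the one-sided Wilcoxon test is locally most powerful among rank tests against certain alternatives. At its attainable levels, therefore, no rank test dominates it. This says nothing about competitors that use more than the ranks. Whether one of them dominates it is an old question, commonly associated with Lehmann. Invariance is not a safe guide here: in the parallel estimation problem, Brown (1988) found that the best invariant estimator of a continuous distribution function can be inadmissible.

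Less is known about two-sided tests. Sugiura (1965) showed that the two-sided Wilcoxon test can be biased. Lehmann and Romano (2005, §6.9) record it as unknown whether the two-sided versions of the standard rank tests are admissible even among rank tests. For contingency tables there is a developed theory, based on the convexity of acceptance regions; see Matthes and Truax (1967) and Berger and Sackrowitz (1997). That theory concerns a fixed, finite set of response categories. I know of no earlier answer to either question for continuous responses.

### 1.2 Three themes: uniformity trials, mixture alternatives, reduction to ranks

The first theme, comparison with the null case $F=G$, resembles a device of Luo, Small, Li and Rosenbaum (2012), who build on Rosenbaum (2007); see also Choi (2021). To study an experiment with interference, they compare it with a uniformity trial, an experiment of the same design in which treated and control units are handled alike. That trial need not be run, because their statistic, built from the placements of Orban and Wolfe (1982), has a known distribution in it.

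They use the comparison to bound an effect. Here a similar comparison bounds the probability of a pattern of ranks. For certain patterns, the probability under arbitrary $F$ and $G$ is at most the probability in a uniformity trial conducted on part of the response scale, and the latter is known exactly. These bounds produce the improved two-sided test.

The second theme, also discussed by Luo et al., is Lehmann's (1953) mixture alternative $(1-\lambda)F+\lambda F^2$, generalized by Conover and Salsburg (1988). One such alternative is enough to defeat every competing rank test. To defeat other competitors, the response scale is cut into strata, and a separate alternative of this kind is placed in each stratum.

The third theme is that an arbitrary procedure depends almost entirely on order when attention is confined to a well chosen set of values. Moran, Snir and Manber (1985) derived such reductions for algorithms from Ramsey's theorem, and Yu and Chow (1991) used a related reduction to prove that the empirical distribution function is minimax. For admissibility, a reduction to ranks alone could erase the difference between a test and its competitor. The reduction used here retains stratum counts, and this keeps the difference visible. An extreme vector of counts is then isolated, much as in Matthes and Truax (1967).

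### 1.3 Outline

Section 2 defines notation. Proposition 1 in §3 shows that one-sided tests are admissible among all tests. Proposition 2 in §4 shows that two-sided tests are dominated by rank tests in large samples. Sections 3 and 4 may be read in either order.

## 2 Notation: The Experiment and the Uniformity Trial

### 2.1 Words, scores and tests

There are $N=m+n$ responses, with $m,n\ge1$. A test is a Borel function of the responses with values in $[0,1]$. The pair $(F,G)$ is *ordered* if $G\ne F$ and $G(t)\le F(t)$ for all $t$, so that treated responses are stochastically larger.

Sort the responses into increasing order, and write $\mathsf x$ for a control and $\mathsf y$ for a treated unit. The result is a *word* $w=w_1\cdots w_N$. A rank test is a function of this word. Put $s_i=1$ if $w_i=\mathsf y$ and $s_i=-1$ otherwise. Given scores $a_1\le\dots\le a_N$ that sum to zero, the linear rank statistic is

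$$T(w)=\sum_{i=1}^N s_i a_i .$$

Throughout, $J$ is a nondecreasing, nonconstant, integrable function on $(0,1)$ with $\int J=0$. Its *exact scores* are

$$a_i=\mathrm E\,J(U_{(i)}), \tag{1}$$

where $U_{(1)}<\dots<U_{(N)}$ are uniform order statistics. Taking $J(u)=u-\frac12$ gives Wilcoxon's test, $J=\Phi^{-1}$ gives the Normal scores test, and $J(u)=-1-\log(1-u)$ gives the Savage test. Centered powers of $u$ give the tests of Conover and Salsburg.

### 2.2 The uniformity trial

In a uniformity trial, both groups have the same continuous distribution $H$. Whatever $H$ may be, the word is uniformly distributed over its $\binom Nn$ values and is independent of the sorted responses.

Write $F_{\mathsf x}=F$ and $F_{\mathsf y}=G$. For an interval $I$ and a word $w$ of any length $k$, define

$$\Lambda_I(w)=k!\int_{t_1<\dots<t_k,\ t_i\in I}\ \prod_{i=1}^k dF_{w_i}(t_i),$$

with value 1 for the empty word. The subscript is omitted when $I$ is the whole line. In the actual experiment, $w$ has probability $\Lambda(w)/\binom Nn$. So $\Lambda(w)$ is the ratio of its probability in the experiment to its probability in a uniformity trial. In a uniformity trial,

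$$\Lambda_I(w)=H(I)^k\quad\text{for every word of length }k. \tag{2}$$

If $W$ is a randomly constructed word, $\Lambda_I(W)$ denotes the average over that construction. Write $p=F(I)$ and $q=G(I)$. Three rules follow from the definition and Fubini's theorem.

*Scaling.* If $w$ has $i$ letters $\mathsf x$ and $j$ letters $\mathsf y$, then $\Lambda_I(w)$ is $p^iq^j$ times its value for the conditional distributions of $F$ and $G$ on $I$. It is zero if $p^iq^j=0$. In particular, $\Lambda_I(\mathsf x^k)=p^k$ and $\Lambda_I(\mathsf y^k)=q^k$.

*Insertion.* Inserting an $\mathsf x$ at random into one of the $k+1$ slots of a word multiplies $\Lambda_I$ by $p$. Inserting a $\mathsf y$ multiplies it by $q$.

*Splitting.* Hold some letters of $w$ aside, so that they cut the remaining letters into segments $w^1,w^2,\ldots$ of lengths $k_1,k_2,\ldots$. Then $\Lambda(w)$ is $k!/\prod k_j!$ times the integral of $\prod_j\Lambda_{I_j}(w^j)$ over the increasing locations of the held letters. Each held letter is integrated against its own distribution, and $I_j$ is the interval that the held letters leave for segment $j$.

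## 3 Admissibility of One-Sided Tests

### 3.1 Preliminaries: statement of the result; Ramsey's theorem

Let $\varphi$ be the test that rejects when $T\ge c$, and let $\alpha$ be its size. The following proposition says that a test which is as good as $\varphi$ must be $\varphi$.

**Proposition 1** *Let $T$ have the scores (1), and let $\mu$ be any continuous distribution. Suppose a test $\psi$ satisfies $\mathrm E_{F,F}\psi\le\alpha$ for every $F$ with a density relative to $\mu$, and $\mathrm E_{F,G}\psi\ge \mathrm E_{F,G}\varphi$ for every ordered pair with densities relative to $\mu$. Then $\psi=\varphi$ almost everywhere with respect to $\mu^N$. In particular, for all $m$, $n$ and $c$, the test $\varphi$ is admissible among all tests against the continuous ordered alternatives.*

The last sentence follows from the rest: given any alternative $(F,G)$, take $\mu=(F+G)/2$, and the two tests have equal power there. Taking $\mu$ to be Normal shows that $\varphi$ remains admissible when the model is restricted to distributions with Lebesgue densities.

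Three simplifications are available.

1. Assume that $\mu$ is uniform on $(0,1)$. The quantile function of $\mu$ is strictly increasing, so it preserves both words and ordered pairs.
2. Assume that $\psi$ is symmetric within each sample. Averaging over permutations preserves power, and an average of numbers in $[0,1]$ equals 0 or 1 only if each number does.
3. Assume that $c$ is not a value of $T$, by lowering it slightly.

Write $D=\psi-\varphi$. It may be viewed as a function $D(\mathbf t,w)$ of the sorted responses $\mathbf t$ and the word.

The proof uses the product form of Ramsey's theorem (Graham, Rothschild and Spencer 1990, §5.1). *Given integers $k_1,\dots,k_N\ge0$, an integer $M$ and a finite number of colors, there is an $R$ with the following property. Let $Z_1,\dots,Z_N$ be sets of size $R$, and color each tuple $(S_1,\dots,S_N)$ with $S_j\subseteq Z_j$ and $|S_j|=k_j$. Then the $Z_j$ have subsets of size $M$ within which all such tuples have the same color.*

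### 3.2 Replacing a competitor by a function of ranks and counts

Divide $(0,N]$ into the $N$ strata $(j-1,j]$. For responses in $(0,N]$, let $\mathbf k=(k_1,\dots,k_N)$ count the responses in each stratum, pooling the two groups.

**Lemma 1** *If $\psi$ satisfies the hypotheses of Proposition 1 but not its conclusion, there is a function $d(\mathbf k,w)$, not identically zero, such that*

*(i) $d(\mathbf k,w)\le0$ when $T(w)>c$, and $d(\mathbf k,w)\ge0$ when $T(w)<c$;*

*(ii) $\mathrm E_{F,F}\,d\le0$ for every continuous $F$ on $(0,N]$;*

*(iii) $\mathrm E_{F,G}\,d\ge0$ for every continuous ordered pair on $(0,N]$.*

*Proof.* There are a word $w_0$ and a number $\eta>0$ such that $\mathcal E=\{\mathbf t:|D(\mathbf t,w_0)|\ge\eta\}$ has positive measure. Fix an integer $R$. By Lebesgue's density theorem, there are disjoint intervals $I_1<\dots<I_N$ such that $\mathcal E$ fills more than the fraction $1-R^{-N}$ of their product.

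Draw a set $Z_j$ of $R$ independent uniform points from each $I_j$. With positive probability, all $R^N$ points of $Z_1\times\dots\times Z_N$ lie in $\mathcal E$. With probability one, every $N$-tuple of distinct points of $\bigcup Z_j$ is a Lebesgue point of $D$, viewed as a function on $(0,1)^N$. Fix sets with both properties.

Let $M\ge N$, and cut $[-1,1]$ into intervals of length $1/M$. Color each $N$-point subset $\mathbf t$ of $\bigcup Z_j$ by recording, for every $w$, the interval that contains $D(\mathbf t,w)$. Apply Ramsey's theorem once for each possible vector of counts $k_j=|\mathbf t\cap Z_j|$. If $R$ is large enough, this leaves subsets of size $M$, again called $Z_j$, on which the color depends only on the counts.

Let $d_M(\mathbf k,\cdot)$ be the value of $D(\mathbf t,\cdot)$ at one such subset with counts $\mathbf k$. Then

$$|D(\mathbf t,w)-d_M(\mathbf k,w)|\le 1/M$$

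for every subset with those counts. Moreover, $d_M$ satisfies (i), and $|d_M((1,\dots,1),w_0)|\ge\eta$. The functions $d_M$ are bounded and have a common finite domain, so a subsequence converges. Its limit $d$ is not zero and satisfies (i).

Now let $F$ and $G$ be continuous on $(0,N]$. Cut each stratum into $M$ equal cells, and send the $i$th cell of stratum $j$ to the $i$th smallest point of $Z_j$. Then add independent uniform noise on $(-e,e)$ to each response. For small $e$ this produces distributions $F'$ and $G'$ with densities on $(0,1)$. They are equal if $F=G$. If $(F,G)$ is ordered, then so is $(F',G')$ for large $M$ and small $e$, because the map is nondecreasing and $F$ and $G$ differ at some cell boundary.

Let $\pi_M$ be the probability that two responses share a cell, so $\pi_M\to0$. When no cell is shared, the map preserves the word and the counts. Letting $e\to0$ and using the Lebesgue points gives

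$$\limsup_{e\to0}\,\big|\mathrm E_{F',G'}D-\mathrm E_{F,G}\,d_M\big|\le 1/M+2\pi_M .$$

The hypotheses on $\psi$ now give (ii) and (iii) as $M\to\infty$ along the subsequence. ∎

### 3.3 Mixture alternatives within strata

To prove Proposition 1, it remains to show that no function $d$ as in Lemma 1 exists. Suppose that one does.

Among the count vectors with $d(\mathbf k,\cdot)\not\equiv0$, let $\mathbf k^*$ minimize $\sum_j(N+1)^jk_j$. The minimizer is unique because $0\le k_j\le N$. Let $F_\epsilon$ be uniform within strata, and let it give stratum $j$ a mass proportional to $\epsilon^{(N+1)^j}$. In the uniformity trial with distribution $F_\epsilon$, the multinomial formula gives

$$\Pr\nolimits_\epsilon(\mathbf k)/\Pr\nolimits_\epsilon(\mathbf k^*)\to0\quad\text{as }\epsilon\to0 \tag{3}$$

for every other $\mathbf k$ with $d(\mathbf k,\cdot)\not\equiv0$.

Suppose first that $J$ is bounded. Put $o_j=k_1^*+\dots+k_{j-1}^*$, $U_{(0)}=0$ and $U_{(N+1)}=1$. Define

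$$h_j(v)=\mathrm E\,J\left\{(1-v)\,U_{(o_j)}+v\,U_{(o_j+k_j^*+1)}\right\},\qquad 0<v<1,$$

and let $h(j-1+v)=h_j(v)$. Note that $h_j(v)$ is nondecreasing in both $v$ and $j$.

Given $U_{(o_j)}$ and $U_{(o_j+k_j^*+1)}$, the $k^*_j$ order statistics between them form a sorted uniform sample. In the uniformity trial, given the counts $\mathbf k^*$, the responses in stratum $j$ also form a sorted uniform sample. Therefore

$$\mathrm E\{h(t_i)\mid\mathbf k^*\}=a_i,\qquad i=1,\dots,N. \tag{4}$$

In particular $h$ is not almost everywhere constant, since $a_1<a_N$.

Let $\bar h=\int h\,dF_\epsilon$. For small $\lambda>0$, let $G_\lambda$ have density $1+\lambda(h-\bar h)$ relative to $F_\epsilon$. With Wilcoxon's scores each $h_j$ is linear, so within each stratum $G_\lambda$ is Lehmann's mixture alternative.

Although $h$ may jump downward between strata, the pair $(F_\epsilon,G_\lambda)$ is ordered. To see this, consider

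$$L(t)=\int_0^t(h-\bar h)\,dF_\epsilon=\{G_\lambda(t)-F_\epsilon(t)\}/\lambda .$$

The stratum means of $h$ are nondecreasing, so $L\le0$ at the integers. Within a stratum $L$ is convex, so $L\le0$ there as well.

The expectation $\mathrm E_{F_\epsilon,G_\lambda}d$ is a polynomial in $\lambda$. By (ii) and (iii), it is zero at $\lambda=0$ and has a nonnegative derivative there. Both quantities are expectations in the uniformity trial, where the word is uniform and independent of the sorted responses. Hence

$$\sum_{\mathbf k}\Pr\nolimits_\epsilon(\mathbf k)\sum_w d(\mathbf k,w)=0,$$

$$\sum_{\mathbf k}\Pr\nolimits_\epsilon(\mathbf k)\sum_w d(\mathbf k,w)\sum_{i:\,w_i=\mathsf y}\mathrm E\{h(t_i)\mid\mathbf k\}\ge0,$$

where the first relation has been used to remove $\bar h$ from the second. The conditional expectations do not depend on $\epsilon$. Divide by $\Pr_\epsilon(\mathbf k^*)$, let $\epsilon\to0$, and use (3) and (4), to obtain

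$$\sum_w d(\mathbf k^*,w)=0,\qquad \sum_w d(\mathbf k^*,w)\,T(w)\ge0. \tag{5}$$

If $J$ is unbounded, apply this argument to its centered truncations and pass to the limit. This is legitimate because the derivation of (5) used only (ii) and (iii), and $\mathbf k^*$ does not depend on the truncation.

By (5), $\sum_w d(\mathbf k^*,w)\{T(w)-c\}\ge0$. By (i), every term of this sum is nonpositive, and any term with $d(\mathbf k^*,w)\ne0$ is negative. This contradicts the choice of $\mathbf k^*$ and proves Proposition 1. ∎

## 4 Can the two-sided test be improved?

### 4.1 Statement of the result

Consider a sequence of experiments with $N\to\infty$ and $\min(m,n)\ge\kappa N$ for a fixed $\kappa>0$. Write $J_N(u)=a_{\lceil Nu\rceil}$, and assume that

$$\int_0^1|J_N-J|\to0. \tag{6}$$

The exact scores (1) satisfy (6): the linear map from $J$ to $J_N$ does not increase the $L^1$ norm, and (6) holds for continuous functions on $[0,1]$, which are dense.

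**Proposition 2** *Assume (6). Let $\varphi$ be a rank test that accepts when $|T-c_0|<\rho$ and rejects when $|T-c_0|>\rho$, where $\rho\to\infty$ and $|c_0|+\rho=o(N)$. For all sufficiently large $N$, there is a rank test $\psi$ with the same size as $\varphi$ such that*

$$\mathrm E_{F,G}\,\psi\ \ge\ \mathrm E_{F,G}\,\varphi\quad\text{for all continuous }F\text{ and }G.$$

*The inequality is strict whenever $F\ne G$ and the two distributions have the same interval as their support.*

For the exact scores of a square integrable $J$, the null distribution of $T$ is asymptotically Normal with mean zero and variance of order $N$ (Hájek and Šidák 1967, Chapter V). At any fixed level $\alpha\in(0,1)$, an equal-tailed test then has $\rho$ of order $\sqrt N$ and $c_0=o(\sqrt N)$. So Proposition 2 covers the two-sided Wilcoxon, Normal scores and Savage tests, with or without randomization at the critical values. They are inadmissible against any class of continuous alternatives that contains a Normal shift.

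The improved test moves some rejection probability from words outside the acceptance region to words inside it. The words outside are mostly alternating, and the words inside contain long runs. Sections 4.2–4.4 show that the second kind is, on average, always at least as probable as the first. Section 4.5 puts them on the correct sides of the boundary.

### 4.2 Alternation is most likely in the uniformity trial

Let $A_{2k}$ be the random word that equals $(\mathsf{xy})^k$ or $(\mathsf{yx})^k$, each with probability $\frac12$.

**Lemma 2** *For every interval $I$, $\ \Lambda_I(A_{2k})\le\{F(I)\,G(I)\}^k$.*

Integrals of this kind also occur in Lyapunov's series for Hill's equation, and the inequality may be known in that setting.

*Proof.* By scaling, assume $F(I)=G(I)=1$ and $k\ge1$. Let $V_1,\dots,V_k$ be the placements $F(Y_j)$ of independent draws $Y_j$ from $G$. Integrating out the letters $\mathsf x$ shows that $\Lambda_I(A_{2k})$ equals $(2k)!/(2\,k!)$ times the expectation of

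$$\Pi=\big(1-V_{(k)}+V_{(1)}\big)\prod_{j=1}^{k-1}\big(V_{(j+1)}-V_{(j)}\big).$$

In a uniformity trial the $V_j$ are uniform, and $\Lambda_I(A_{2k})=1$ by (2). So it suffices to show that uniform placements maximize $\mathrm E\,\Pi$.

Let $\sigma_v(t)=\operatorname{sign}(t-v)$, an element of $L^2(0,1)$. The Gram determinant of $\sigma_{V_1},\dots,\sigma_{V_k}$ is $4^{k-1}\Pi$. Indeed, a linear change with determinant $\pm1$ turns these functions into $(\sigma_{V_{(1)}}+\sigma_{V_{(k)}})/2$ and the successive differences $\sigma_{V_{(j)}}-\sigma_{V_{(j+1)}}$, which have disjoint supports.

The functions $e^{\mathrm i\omega t}$, with $\omega$ an odd multiple of $\pi$, are an orthonormal basis, and

$$\int_0^1\sigma_v(t)\,e^{\mathrm i\omega t}\,dt=\frac{2\mathrm i}{\omega}\,e^{\mathrm i\omega v}.$$

By the Cauchy–Binet formula, summing over sets $S$ of $k$ such frequencies,

$$4^{k-1}\Pi=\sum_S\Big(\prod_{\omega\in S}\frac4{\omega^2}\Big)\Big|\det\big(e^{\mathrm i\omega V_j}\big)_{\omega\in S,\,j\le k}\Big|^2 .$$

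Expanding the determinants and using independence gives Andréief's identity,

$$\mathrm E\,\Big|\det\big(e^{\mathrm i\omega V_j}\big)\Big|^2=k!\,\det\big(\mathrm E\,e^{\mathrm i(\omega-\omega')V_1}\big)_{\omega,\omega'\in S}.$$

The last matrix is positive semidefinite with unit diagonal, so its determinant is at most 1 by Hadamard's inequality. When $V_1$ is uniform, it is the identity matrix for every $S$. ∎

### 4.3 A word that nearly alternates

The next word shifts $T$ by a definite amount, yet its probability responds only weakly to the direction of an effect. Let $\ell$ and $K$ be positive even integers, and let $r$ be an integer, with

$$r\ge2,\qquad K^2r\le\ell. \tag{7}$$

Construct a random word $C_+$ as follows, making all choices independently.

1. Form a left piece by inserting $K$ extra letters $\mathsf x$ at random into $A_{\ell-K}$. Form a right piece by inserting $K$ extra letters $\mathsf y$ at random into another copy of $A_{\ell-K}$. Let the middle piece be $A_{2\ell}$.
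2. Join the three pieces in order, with one joining letter between each adjacent pair. Each joining letter is $\mathsf x$ or $\mathsf y$ with probability $\frac12$.
3. For each of the two joining letters, insert the opposite letter at random into the whole word.

Then $C_+$ has $2\ell+2$ letters of each kind. Let $C_-$ be $C_+$ with $\mathsf x$ and $\mathsf y$ interchanged.

**Lemma 3** *Under (7), for all continuous $F$ and $G$ and all real $\tau$,*

$$e^{(r-2)\tau}\Lambda(C_+)+e^{-(r-2)\tau}\Lambda(C_-)\le2\cosh(r\tau), \tag{8}$$

*with strict inequality if $F\ne G$.*

*Proof.* The comparison is with the uniformity trial in which both groups have distribution $H=(F+G)/2$. By the insertion rule, step 3 does not change $\Lambda$. Split the word of step 2 at its two joining letters. Since each is equally likely to be $\mathsf x$ or $\mathsf y$, their locations $t<t'$ are integrated against $dH(t)\,dH(t')$.

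Let the three resulting intervals have masses $p_j$ under $F$, $q_j$ under $G$, and $u_j=(p_j+q_j)/2$ under $H$. By (2) and the splitting rule,

$$d\nu=\frac{(4\ell+2)!}{\ell!\,(2\ell)!\,\ell!}\;u_1^{\ell}\,u_2^{2\ell}\,u_3^{\ell}\;dH(t)\,dH(t')$$

is a probability measure on $\{t<t'\}$.

Locations at which some $p_jq_j=0$ contribute nothing to (8). At the other locations, write $p_j=u_je^{\xi_j}/\cosh\xi_j$ and $q_j=u_je^{-\xi_j}/\cosh\xi_j$. By Lemma 2 and the insertion rule, the three pieces of $C_+$ contribute at most

$$\frac{u_1^\ell\,e^{K\xi_1}}{\cosh^\ell\xi_1},\qquad \frac{u_2^{2\ell}}{\cosh^{2\ell}\xi_2},\qquad \frac{u_3^\ell\,e^{-K\xi_3}}{\cosh^\ell\xi_3}.$$

For $C_-$, replace $K$ by $-K$. So the left side of (8) is at most

$$2\int\frac{\cosh\{(r-2)\tau+K\xi_1-K\xi_3\}}{\cosh^\ell\xi_1\,\cosh^{2\ell}\xi_2\,\cosh^\ell\xi_3}\;d\nu, \tag{9}$$

with the integrand taken to be zero at the excluded locations.

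By (7), $(1-2/r)^2+2K^2/\ell\le1$. The Cauchy–Schwarz inequality then gives

$$\{(r-2)\tau+K\xi_1-K\xi_3\}^2\le r^2\tau^2+\ell\xi_1^2+\ell\xi_3^2 .$$

The function $z\mapsto\log\cosh\sqrt z$ is increasing, concave and zero at zero, so it is subadditive. Hence the numerator in (9) is at most $\cosh(r\tau)\cosh^\ell\xi_1\cosh^\ell\xi_3$. The integrand is therefore at most $\cosh(r\tau)/\cosh^{2\ell}\xi_2$, which proves (8).

If $F\ne G$, then $F-G$ is a nonconstant continuous function of $H$. So $p_2\ne q_2$ with positive $\nu$-probability, and the inequality is strict. ∎

### 4.4 An exchange that never loses power

Let $k_1,k_2\ge0$ be even, with $k_1+k_2=4\ell+4$. In a word of length $N$, mark off five segments of lengths $r$, $k_1$, $4\ell+4$, $k_2$ and $r$, in that order, with one letter between successive segments. Fix all letters outside the segments.

Table 1 fills the segments in two ways, defining random words $W_{\rm in}$ and $W_{\rm out}$. Every row uses $r+4\ell+4$ letters of each kind.

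Table 1: The five segments. Each random word chooses one of its rows with equal probabilities, and random entries in a row are independent. Here $\tilde{\mathsf x}^r$ is $\mathsf x^{r-1}$ with one $\mathsf y$ inserted at random, and $\tilde{\mathsf y}^r$ is $\mathsf y^{r-1}$ with one $\mathsf x$ inserted at random.

| Word | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| $W_{\rm in}$ | $\mathsf x^r$ | $\mathsf x^{k_1}$ | $\mathsf y^{4\ell+4}$ | $\mathsf x^{k_2}$ | $\mathsf y^r$ |
| $W_{\rm in}$ | $\mathsf x^r$ | $\mathsf y^{k_1}$ | $\mathsf x^{4\ell+4}$ | $\mathsf y^{k_2}$ | $\mathsf y^r$ |
| $W_{\rm in}$ | $\mathsf y^r$ | $\mathsf x^{k_1}$ | $\mathsf y^{4\ell+4}$ | $\mathsf x^{k_2}$ | $\mathsf x^r$ |
| $W_{\rm in}$ | $\mathsf y^r$ | $\mathsf y^{k_1}$ | $\mathsf x^{4\ell+4}$ | $\mathsf y^{k_2}$ | $\mathsf x^r$ |
| $W_{\rm out}$ | $\tilde{\mathsf x}^r$ | $A_{k_1}$ | $C_+$ | $A_{k_2}$ | $\tilde{\mathsf y}^r$ |
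| $W_{\rm out}$ | $\tilde{\mathsf y}^r$ | $A_{k_1}$ | $C_-$ | $A_{k_2}$ | $\tilde{\mathsf x}^r$ |

**Lemma 4** *Under (7), $\Lambda(W_{\rm out})\le\Lambda(W_{\rm in})$ for all continuous $F$ and $G$. The inequality is strict if $F\ne G$ and both have the same interval as their support.*

*Proof.* Split both words at the fixed letters. The constants and the integrating measures are the same, so it suffices to compare the integrands. Let $p_j$ and $q_j$ now be the masses of the interval left for segment $j$. Put

$$P=p_1q_5,\qquad Q=q_1p_5,\qquad B=(p_2q_2)^{k_1/2}(p_3q_3)^{2\ell+2}(p_4q_4)^{k_2/2}.$$

By the inequality of arithmetic and geometric means, the integrand for $W_{\rm in}$ satisfies

$$\frac{P^r+Q^r}2\cdot\frac{p_2^{k_1}q_3^{4\ell+4}p_4^{k_2}+q_2^{k_1}p_3^{4\ell+4}q_4^{k_2}}2\ \ge\ B\,\frac{P^r+Q^r}2 .$$

The integrand for $W_{\rm out}$ is zero if $PQB=0$. Otherwise, let $\lambda_\pm$ be the values of $\Lambda(C_\pm)$ for the conditional distributions on the third interval, and put $e^{2\tau}=P/Q$. By scaling, insertion and Lemma 2, the integrand is at most

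$$B\,\frac{P^{r-1}Q\,\lambda_++PQ^{r-1}\lambda_-}2=B\,(PQ)^{r/2}\,\frac{e^{(r-2)\tau}\lambda_++e^{-(r-2)\tau}\lambda_-}2 .$$

By Lemma 3, this is at most $B(PQ)^{r/2}\cosh(r\tau)=B(P^r+Q^r)/2$.

If $F\ne G$ have a common interval of support, then $PQB>0$ almost everywhere. The conditional distributions on the third interval differ whenever its endpoints are close enough to the ends of the support. Such locations have positive measure, and at them Lemma 3 is strict. ∎

### 4.5 Placing the words on opposite sides of the boundary

To prove Proposition 2, it remains to choose the segments and the fixed letters. All statements below are for sufficiently large $N$.

*Constants.* The function $v\mapsto\int_v^1J$ is concave, vanishes at 0 and 1, and is not identically zero. So it is positive on $[\kappa,1-\kappa]$. By (6), there is then a $\theta>0$ such that $\max_wT\ge2\theta N$ and $\min_wT\le-2\theta N$.

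Choose $u_0\in(0,1)$ such that $J(u)<J(v)$ whenever $u<u_0<v$. By (6), the $J_N$ are uniformly integrable. So there is a $\delta>0$ with $13\delta<\min(\kappa,u_0,1-u_0)$ and

$$\sum_{i\in S}|a_i|\le\theta N/2\quad\text{whenever }|S|\le26\delta N. \tag{10}$$

Call position $i$ *central* if $\delta N<i\le(1-\delta)N$. The scores are monotone and $\sum|a_i|=O(N)$, so there is a constant $b$ with $|a_i|\le b$ at all central positions.

Put $\ell=2\lfloor\delta N/2\rfloor$ and $i_0=\lfloor u_0N\rfloor$. Monotonicity and (6) imply that $J_N\to J$ at continuity points of $J$. So there is a constant $\gamma>0$ with

$$a_{i_0+\ell}-a_{i_0-\ell}\ge\gamma. \tag{11}$$

Fix an even integer $K>25b/\gamma$. Let segment 3 occupy positions $i_0-2\ell-1,\dots,i_0+2\ell+2$. Provided $r\le\ell$, all five segments are then central.

*Choice of $k_1$ and $k_2$.* Let $\beta$ be the sum of the scores in segments 2 and 4, minus their sum in segment 3. Then $\beta\ge0$ when $k_1=0$, and $\beta\le0$ when $k_2=0$. Raising $k_1$ by two changes $\beta$ by at most $4b$. So choose $k_1$ and $k_2$ with $|\beta|\le4b$.

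*Choice of $r$.* Let $g(r)$ be the sum of the scores in segment 5, minus their sum in segment 1. By (11), each increment of $g$ lies between $\gamma$ and $2b$. Take the largest $r\le\ell$ with $g(r)\le\rho-9b$. Since $\rho\to\infty$ and $\rho=o(N)$, it follows that $r\to\infty$ and $r=o(N)$. So (7) holds, and

$$\rho-11b<g(r)\le\rho-9b. \tag{12}$$

*Choice of the fixed letters.* Put $\mathsf x$ in every position that is not central. Call the central positions outside the segments *free*. At most $13\delta N$ positions are not free. The free positions must receive $n-r-4\ell-4$ letters $\mathsf y$, with $\mathsf x$ in the rest, and this is possible because $13\delta<\kappa$.

Suppose these letters $\mathsf y$ occupy the highest free positions. Then at most $13\delta N$ free positions disagree with the word $\mathsf x^m\mathsf y^n$ that maximizes $T$. By (10), the fixed letters contribute at least $\theta N$ to $T$. In the same way, if the letters $\mathsf y$ occupy the lowest free positions, the contribution is at most $-\theta N$.

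One arrangement can be turned into the other by exchanging two free letters at a time, and each exchange alters the contribution by at most $4b$. Since $c_0=o(N)$, some arrangement contributes an amount within $4b$ of $c_0$. Use that arrangement.

*The words $W_{\rm in}$ are accepted.* Their segments contribute $\pm g(r)\pm\beta$. By (12),

$$|T(W_{\rm in})-c_0|\le4b+(\rho-9b)+4b<\rho .$$

*The words $W_{\rm out}$ are rejected.* Consider the row of Table 1 that contains $C_+$. Segments 1 and 5 contribute at least $g(r)-4b$.

Each of segments 2, 3 and 4 has equally many letters of the two kinds. Within such a segment, let $e_i$ be the number of letters $\mathsf x$ minus the number of letters $\mathsf y$, up to and including position $i$. Summation by parts shows that the segment contributes

$$\sum_i e_i\,(a_{i+1}-a_i),$$

where the sum omits the last position of the segment.

Always $e_i\ge-3$. The alternating pieces together contribute at least $-1$ to $e_i$. Each joining letter, together with its opposite, contributes at least $-1$. The extra letters contribute at least zero, because every extra $\mathsf x$ precedes every extra $\mathsf y$.

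For $i_0-\ell\le i\le i_0+\ell$, all the extra letters $\mathsf x$ have appeared and no extra $\mathsf y$ has, so $e_i\ge K-3$. The scores rise by at most $2b$ over all the central positions. So, by (11), segments 2–4 contribute at least $K\gamma-6b$. Altogether,

$$T(W_{\rm out})-c_0\ \ge\ -4b+(\rho-11b)-4b+(K\gamma-6b)\ >\ \rho .$$

The row that contains $C_-$ interchanges the letters in all five segments, so it gives $T(W_{\rm out})-c_0<-\rho$.

*The improved test.* Define

$$\psi(w)=\varphi(w)+\Pr(W_{\rm in}=w)-\Pr(W_{\rm out}=w),$$

where the probabilities refer to the constructions in Table 1. Since $\varphi=0$ at every value of $W_{\rm in}$ and $\varphi=1$ at every value of $W_{\rm out}$, the function $\psi$ takes values in $[0,1]$. Finally,

$$\mathrm E_{F,G}(\psi-\varphi)=\{\Lambda(W_{\rm in})-\Lambda(W_{\rm out})\}\Big/\binom Nn .$$

By (2) this is zero when $F=G$, and Lemma 4 gives the remaining claims of Proposition 2. ∎

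### 4.6 Matched pairs

The conclusion carries over to $N$ independent pair differences from a continuous distribution, tested for symmetry about zero.

**Corollary 1** *At any fixed level in $(0,1)$, the equal-tailed Wilcoxon signed rank test is inadmissible among signed rank tests for all sufficiently large $N$.*

*Proof.* Consider the event that exactly $n=\lfloor N/2\rfloor$ differences are positive. Given the signs, the absolute values of the negative and of the positive differences are two independent samples. Under symmetry they have the same distribution.

On this event, the signed rank test is a test $\varphi$ as in Proposition 2, with Wilcoxon's scores, $|c_0|\le\frac12$, and $\rho$ of order $\sqrt N$. Replace it by $\psi$ on this event, and leave it unchanged elsewhere. The size is unchanged and the power never falls. The power rises under any nonzero Normal shift, because the two distributions of absolute values then differ and both have support $[0,\infty)$. ∎

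## 5 Summary

One-sided and two-sided rank tests behave differently. At an attainable level, a one-sided test with exact monotone scores cannot be dominated against ordered alternatives, even by a test that uses the numerical responses. In large samples of comparable size, the corresponding two-sided test is dominated by a test that uses only ranks, and no restriction on the alternatives is needed for this. Both proofs rest on the known behavior of ranks in a uniformity trial.

The results have limits. Proposition 1 does not cover randomization at the critical value, nor the smaller model in which $G$ must be a shift of $F$. Proposition 2 does not determine which small sample sizes, if any, leave the two-sided test admissible. The improved test is randomized, and its gain in power is at most the average probability of four particular words, so it settles admissibility but offers no practical reason to abandon Wilcoxon's test.
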